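\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand\R{\mathbb{R}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\CD{\mathcal D}
\newcommand\CE{\mathcal E}
\newcommand\CG{\mathcal G}
\newcommand\CS{\mathcal S}
\newcommand\CZ{\mathcal Z}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{heuristic}[theorem]{Heuristic}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Joint tail bounds for eigenvalues]{Random matrices: joint tail bounds for eigenvalues at stretched exponential scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the probability that all $n$ eigenvalues of a Wigner matrix lie within $\delta$ mean spacings of prescribed positions, for $\delta$ as small as $\exp(-n^c)$. Up to an arbitrarily small loss in the exponent, the bound is the one suggested by the GOE density, repulsion included. The entries may be discrete. We deduce joint tail bounds for linearly many gaps, with the GOE exponents, down to probabilities $\exp(-n^{1+c})$.
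\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be a random real symmetric $n\times n$ matrix with eigenvalues $\lambda_1\le\dots\le\lambda_n$ and gaps $\delta_i:=\lambda_{i+1}-\lambda_i$. This paper is about the joint behaviour of all the eigenvalues at scales far below the mean spacing $n^{-1/2}$. Three ensembles will be covered.

{\it Wigner matrices.} The entries of $X_n$ on and above the diagonal are independent. Those above it are copies of a fixed sub-gaussian variable $\xi$ of mean $0$ and variance $1$. Those on it are copies of a fixed sub-gaussian variable, which may be constant.

{\it Low rank perturbations.} Here $M_n=F_n+X_n$, where $F_n$ is deterministic and symmetric, with rank at most $\sqrt n$ and norm $n^{O(1)}$. The letter $M_n$ refers to this model from now on.

{\it Random graphs.} For fixed $0<p<1$, the adjacency matrix of $G(n,p)$ is a constant multiple of such an $M_n$, with $F_n$ of rank one.

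\vskip2mm
The spectrum of the GOE has a density proportional to $\prod_{i<j}|x_i-x_j|\,e^{-\sum x_i^2/4}$. Thus pinning an eigenvalue to within $\delta$ spacings costs a factor $\delta$, squeezing a gap to that size costs $\delta^2$, and these costs multiply. The spectrum of a random sign matrix has no density, so the same rule must break down at some scale.

\begin{question}\label{q}
For a discrete random matrix, estimate $\P(\max_i|\lambda_i-x_i|\le\delta n^{-1/2})$, and the probability that many gaps are at most $\delta n^{-1/2}$ at once. For how small a $\delta$ does the GOE prediction survive?
\end{question}

We recall what is known for a few eigenvalues. Tao and Vu \cite{TV} proved that the spectrum is simple with high probability. Nguyen, Tao and Vu \cite{NTV} obtained $\P(\delta_i\le\delta n^{-1/2})=O(\delta)$ for polynomially small $\delta$, a weaker bound for $\delta\ge\exp(-n^c)$, and the first repulsion estimates for discrete entries. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} showed, when the diagonal entries are also copies of $\xi$, that
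$$\P(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2})\le(C\delta)^l+2e^{-cn}\qquad(\delta\ge0,\ l<cn).$$
Nguyen \cite{Ng} treated overcrowding in one interval, and Han \cite{Han1,Han2} treated a bounded number of separate locations. Sharp repulsion exponents for smooth entries are in \cite{ESY,BEYY}. The law of the smallest gap was found by Bourgade \cite{Bo} under a smoothness assumption, and by Zhang \cite{Zh} for complex entries with sufficiently many atoms.

For discrete entries none of these estimates goes below $e^{-O(n)}$. This is a natural limit for Littlewood--Offord arguments, which draw their randomness from a bounded number of rows, each carrying $O(n)$ bits. The events in Question \ref{q} should have probability $\delta^{\Theta(n)}$, which is much smaller. Certain exact coincidences are known to be superexponentially rare: Costello and Williams \cite{CW} bound the probability that a random graph has integral spectrum by $2^{-cn^{3/2}}$, using an eigenvalue of very high multiplicity. Such an argument says nothing about a general spectrum, or about approximate coincidences.

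We will prove the upper bound predicted by the GOE for all $\delta\ge\exp(-n^c)$, up to a small loss in the exponent. In place of inverse Littlewood--Offord theorems we use an entropy argument that collects randomness from polynomially many blocks of rows.

\section{Main results}

Our main theorem is a small ball estimate for the whole spectrum.

\begin{theorem}[Small ball estimate for the spectrum]\label{thm:main}
For any fixed integer $r\ge1$ and $\eta>0$ there is $c>0$ such that the following holds for large $n$. For all $\exp(-n^c)\le\delta\le1$ and all $x_1\le\dots\le x_n$,
$$\P\Big(\max_i|\lambda_i(M_n)-x_i|\le\frac{\delta}{\sqrt n}\Big)\le\Big(\frac n\delta\Big)^{\eta n}\delta^n\prod_{0<j-i<r}\min\big\{1,\ \delta+\sqrt n\,(x_j-x_i)\big\}.$$
\end{theorem}

The factor $\delta^n$ is the volume of the box in units of the spacing, and its exponent cannot be improved (Corollary \ref{cor:graphs}). The product is the short range part of the Vandermonde determinant. Summing over boxes gives a bound for any prescribed pattern of gaps.

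\begin{theorem}[Joint tail bound for gaps]\label{thm:gaps}
For any fixed $r\ge1$ and $\eta>0$ there is $c>0$ such that, for large $n$, all $\exp(-n^c)\le\delta\le1$ and all $t_1,\dots,t_{n-1}\in[\delta,\infty]$,
$$\P\big(\sqrt n\,\delta_i\le t_i\ \text{for all }i\big)\le\Big(\frac n\delta\Big)^{\eta n}\prod_i\min\{1,t_i\}\prod_{0<j-i<r}\min\{1,t_i+\dots+t_{j-1}\}.$$
\end{theorem}

Taking $r=l+1$ and a union bound over at most $2^n$ sets of positions, we obtain

\begin{corollary}\label{cor:clusters}
For any fixed $l\ge1$ and $\eps,\eta>0$ there is $c>0$ such that the following holds for large $n$. If $\exp(-n^c)\le\delta\le n^{-\eps}$ and $t\ge\eps n$, then the probability that $M_n$ has $t$ disjoint groups of $l+1$ consecutive eigenvalues, each of width at most $\delta n^{-1/2}$, is at most
$$\delta^{(1-\eta)\,t\,l(l+3)/2}.$$
\end{corollary}

The exponent $l(l+3)/2$ is that of the GOE. It is the codimension of the set of symmetric matrices with an eigenvalue of multiplicity $l+1$. Each small gap therefore costs $\delta^2$ and each tight triple costs $\delta^5$, compared with $\delta$ and $\delta^3$ for a single group in \cite{NTV}.

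These results fall short of a complete answer to Question \ref{q}. We expect Theorem \ref{thm:main} to hold for $\delta\ge e^{-cn}$, which would be best possible for sign matrices, whereas our exponent $c$ is small. The loss $(n/\delta)^{\eta n}$ leaves no information about $o(n)$ gaps, and we do not prove a lower bound in Corollary \ref{cor:clusters}.

\section{Applications}

\subsection{Repeated and prescribed eigenvalues}
A single repeated eigenvalue can occur with probability $e^{-O(n)}$, for instance when three rows agree. Linearly many coincidences are much rarer, wherever they are located. No arithmetic assumption on $\xi$ is needed.

\begin{corollary}
For any fixed $\eps>0$ there is $c>0$ such that, for large $n$, each of the following events has probability at most $\exp(-n^{1+c})$:
\begin{enumerate}[(i)]
\item $M_n$ has at most $(1-\eps)n$ distinct eigenvalues;
\item at least $\eps n$ eigenvalues of $M_n$ lie in a given set $S\subset\R$ with $|S|\le\exp(n^c)$.
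\end{enumerate}
\end{corollary}

\begin{proof}
Let $2c$ be an exponent valid in Theorems \ref{thm:main} and \ref{thm:gaps} for $r=1$ and $\eta=\eps/2$, and put $\delta=\exp(-n^{2c})$. In (i) at least $\eps n$ gaps vanish, so the probability is at most $2^n(n/\delta)^{\eps n/2}\delta^{\eps n}$. In (ii) we may discard the event $\|X_n\|>n$, which has probability $e^{-\Omega(n^2)}$. The spectrum then lies in one of $n^{O(n)}|S|^n\delta^{-(1-\eps)n}$ boxes, and we apply Theorem \ref{thm:main} to each.
\end{proof}

\subsection{The information in the spectrum of a graph}
Haemers conjectured that almost all graphs are determined by their spectrum. This remains open, although Xiang \cite{Xi} has proved the version in which the spectrum of the complement is also given. We can determine how much is learned from an approximate spectrum.

\begin{corollary}\label{cor:graphs}
Let $\eps>0$ be fixed, and let $\exp(-n^{o(1)})\le\delta\le n^{-\eps}$. Round all eigenvalues down to multiples of $\delta n^{-1/2}$. Then graphs on $n$ vertices have $\delta^{-(1+o(1))n}$ different rounded spectra, and none is shared by more than a fraction $\delta^{(1-o(1))n}$ of the labelled graphs.
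\end{corollary}

\begin{proof}
The second claim is Theorem \ref{thm:main} for $G(n,1/2)$, and it gives the lower bound in the first. Since $\sum\lambda_i^2\le n^2$, the integers $\lfloor\sqrt n\lambda_i/\delta\rfloor+i$ form a strictly increasing vector of length $O(n^{3/2}/\delta)$. There are at most $O(n/\delta)^n/n!=O(1/\delta)^n$ of these.
\end{proof}

\section{Proof strategy}

We condition on the event in Theorem \ref{thm:main} and study the resulting matrix. Its entries are no longer independent, but it retains the following properties. Fix a small $\theta>0$, put $Q:=n^\theta$, and let $\mu_m$ be the law of the Wigner matrix $X_m$.

\begin{definition}
A random symmetric $m\times m$ matrix $X$, with $n/2\le m\le n$, is \emph{admissible} if its law is invariant under simultaneous permutations of rows and columns, its relative entropy with respect to $\mu_m$ is at most $nQ$, and $\|X\|\le Q\sqrt n$ almost surely.
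\end{definition}

Principal minors of size at least $n/2$ are again admissible. Write $X=U\Lambda U^T$, where $\Lambda$ lists the eigenvalues in increasing order and $U$ is uniformly distributed among the orthogonal matrices for which this holds. The vectors $U_l:=U^Te_l$ are exchangeable. Let $[x]_\rho$ denote $x$ with its coordinates rounded down to multiples of $\rho$, and let $H_\rho(x):=H([x]_\rho)$ be the Shannon entropy at scale $\rho$. The key step is to quantify

\begin{heuristic}
Even after conditioning on a rare event, a long string of digits of each eigenvector coordinate is random.
\end{heuristic}

\begin{theorem}[Entropy of eigenvectors]\label{thm:entropy}
Let $\theta$ be sufficiently small and let $X$ be admissible of size $n$. If $1\le K\le n/Q^2$ and $\log n\le s=o(Q)$, then
$$H_{e^{-s}}(\sqrt nU_1,\dots,\sqrt nU_K)\ge(1-O(\theta))Kns.$$
\end{theorem}

Here is how this implies Theorem \ref{thm:main}. Suppose the event has probability $e^{-\Delta}$. Redraw a block of entries from its conditional law given the others. The new matrix has essentially the same spectrum, and the new block carries at most $\Delta$ units of information about the old matrix. But the equality of the two spectra nearly determines $r$ of the vectors $U_l$ from the other vectors indexed by the block. Since these $r$ vectors have almost maximal entropy, $\Delta$ must be large.

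To prove Theorem \ref{thm:entropy} we add rows to the matrix a block at a time. The new vectors $U_l$ contain the same information as the sums $\sum_l y_lU_l$ formed from the old ones, where $y$ is a new row. The leading $\Theta(\log n)$ digits of these sums are random, by a central limit argument. Their later digits inherit the randomness of the old vectors, shifted to the right. So each round produces $\Theta(\log n)$ further random digits.

Several ingredients are borrowed. Counting entropy scale by scale under convolution follows the work of Hochman \cite{Ho} on self-similar measures, and entropy inequalities for eigenvectors were used by Backhausz and Szegedy \cite{BS} for regular graphs. Lemma \ref{lem:decomp} is a variant of the pinning lemma (see \cite{EM}), derived from the optimality conditions of rate distortion theory \cite{Cs}. The Vandermonde factor arises from interlacing patterns, as in \cite{Ba}.

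\subsection{Notation}
Implied constants may depend on the sub-gaussian moments, on $r$, and on the exponent in $\|F_n\|=n^{O(1)}$. They do not depend on the small fixed parameters $\theta,\kappa,\eps$. Terms $o(\cdot)$, and the meaning of ``$n$ is large'', may depend on all fixed quantities. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm. Mutual information is denoted by $I$, and $W_2$ is the quadratic Wasserstein distance. The letter $g$ denotes a standard gaussian vector independent of everything else. Throughout,
$$k:=\lfloor n/Q^4\rfloor.$$
We use freely that a $p\times q$ matrix ($p,q\le n$) with independent centred sub-gaussian entries, or a Wigner matrix, has norm greater than $t\sqrt n$ with probability $e^{-\Omega(t^2n)}$ once $t$ exceeds a constant.

Section \ref{sec:tools} collects some tools, and Section \ref{sec:reduction} deduces the main results from Theorem \ref{thm:entropy}. That theorem is proved in Sections \ref{sec:coarse} and \ref{sec:fine}.

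\section{Entropy and resampling}\label{sec:tools}

\begin{lemma}\label{lem:round}
Let $x,x'\in\R^N$ be square integrable random vectors, let $\CS$ be a random variable, and let $0<\rho\le\sigma$.
\begin{enumerate}[(i)]
\item If $x'$ is a function of $\CS$ and $\E|x-x'|^2\le A^2\rho^2N$, then $H_\rho(x|\CS)\le N\log(1+A)+O(N)$.
\item $H_\rho(x|\CS)\le H_\sigma(x|\CS)+N\log(\sigma/\rho)+O(N)$. If $\E|x-x'|^2\ll\rho^2N$, then $H_\rho(x|\CS)=H_\rho(x'|\CS)+O(N)$.
\item If $\E|x-x'|^2\ll\sigma^2N$ and $\CZ$ determines $[x]_\sigma$, then
$$H_\rho(x'|\CS)\ge H_\sigma(x|\CS)+H_\rho(x'|\CS,\CZ)-O(N).$$
\item $I(x;x+\rho g|\CS)=H_\rho(x|\CS)+O(N)$.
\item $I(x;x+\rho g|\CS)$ and $I(x';x'+\rho g|\CS)$ differ by at most $\rho^{-1}(N\E|x-x'|^2)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An integer variable with second moment $A^2$ has entropy at most $\log(1+A)+O(1)$. Subadditivity and Jensen's inequality give (i). Parts (ii) and (iii) follow from (i) and the chain rule. For (iv), note that $H_\rho(x|x+\rho g)$ and $I(x;x+\rho g|[x]_\rho,\CS)$ are both $O(N)$. For (v), differentiate the differential entropy of $x+t(x'-x)+\rho g$ in $t$. Up to sign, the derivative is the expected inner product of $x'-x$ with the score, and the score has $L^2$ norm at most $\sqrt N/\rho$.
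\end{proof}

We next compare dependent entries with independent ones. Bolley and Villani \cite{BV} showed that a sub-gaussian law $\mu$ on $\R$ satisfies $W_2^2(\nu,\mu)\ll D+\sqrt D$, where $D$ is the relative entropy of $\nu$ with respect to $\mu$. Coupling one coordinate at a time, as in \cite{Ma}, and applying Jensen's inequality gives the following.

\begin{lemma}\label{lem:transport}
Let $\mu$ be a product of $p$ uniformly sub-gaussian laws. Suppose that the conditional law of $y\in\R^p$ given $\CS$ has average relative entropy $D$ with respect to $\mu$. Then $y$ can be coupled with a vector $y^\circ$ of law $\mu$, independent of $\CS$, so that $\E|y-y^\circ|^2\ll D+\sqrt{pD}$.
\end{lemma}

Let $\gamma_1<\dots<\gamma_m$ be the quantiles of the semicircle law on $[-2,2]$. For a Wigner matrix whose diagonal entries are copies of $\xi$, the rigidity theorem \cite{EYY} gives $\E\sum_a(\lambda_a/\sqrt m-\gamma_a)^2=O(1)$. By Lemma \ref{lem:transport} and the Hoffman--Wielandt inequality, both $X_m$ and every admissible $X$ satisfy
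\begin{equation}\label{rigid}
\E\sum_a(\lambda_a/\sqrt m-\gamma_a)^2\le n^{0.6}.
\end{equation}

Now let $X$ be admissible of size $m$, and let $T,T'$ be disjoint sets of $k$ indices. Let $t=k$ or $n^{0.7}\le t\le k/Q$, and place $\lfloor k/t\rfloor$ disjoint $t\times t$ blocks along the diagonal of $T\times T'$. Form $X^*$ by redrawing the entries in these blocks, and their mirror images, from their conditional law given all other entries. Then $X^*$ has the same law as $X$. We also allow conditioning on an extra variable $\pi$, provided that the law of $X$ given $\pi$ has relative entropy at most $nQ$. Let $E$ be the $T\times T'$ submatrix of $X^*-X$.

\begin{lemma}\label{lem:resample}
There is a matrix $E^\circ$, supported on the blocks and with independent entries distributed as a difference of two independent copies of $\xi$, such that $\E|E-E^\circ|^2\le kt/Q^3$. Moreover, let $V\in\R^{m\times k}$ be any random matrix with $\|V\|\le\sqrt n$, let $\CS$ be any random variable, and let $e^{-o(Q)}\le\rho\le2$. Then
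$$H_\rho(VE/\sqrt t\,|\CS)\ge H_\rho(V|\CS)-O(kn\log Q).$$
\end{lemma}

\begin{proof}
By the chain rule, the old and new entries together have relative entropy at most $2nQ$ with respect to the product law. Lemma \ref{lem:transport} gives the first claim.

We next show that on average $O(k/Q)$ singular values of $E$ are smaller than $\sqrt t/Q$. Delete $q=\lceil t/Q\rceil$ columns from a block of $E^\circ$. By the Hanson--Wright inequality \cite{RV}, with probability $1-e^{-\Omega(q)}$ each remaining column is at distance at least $\sqrt q$ from the span of the others. The identity $\sum s_i^{-2}=\sum\operatorname{dist}_i^{-2}$ of \cite{TVK} then gives $\sum s_i^{-2}\le t/q$, so $O(t/Q)$ singular values $s_i$ are below $2\sqrt t/Q$. Restoring the columns adds at most $q$ to the count. The indices outside the blocks add $O(k/Q)$, and passing to $E$ adds at most $Q^2|E-E^\circ|^2/t$ by the Hoffman--Wielandt inequality.

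Reveal $\tilde E:=[E]_{\rho n^{-10}}$. Reveal also $[Vv]_{\rho n^{-10}}$ for each left singular vector $v$ of $\tilde E$ with singular value below $\sqrt t/2Q$. The entropy of these data is $O(k^2+nk/Q)\cdot o(Q)=o(kn)$. Together with $[VE/\sqrt t]_\rho$ they determine $V$ up to an error $O(Q\rho\sqrt{kn})$. Now apply Lemma \ref{lem:round}(i).
\end{proof}

\section{From eigenvectors to eigenvalues: proof of Theorems \ref{thm:main} and \ref{thm:gaps}}\label{sec:reduction}

Put $L:=\log(n/\delta)$. We will choose constants $C_1,C_2,C_3,\beta=O(1)$ in this order, then a small $\kappa$ depending on $\eta$, then $\theta$, and finally $c=\theta/2$. Set
$$s:=\beta L=o(Q),\qquad\rho:=e^{-s},\qquad\omega:=n^{-1/2}e^{-\kappa L}.$$

\subsection{Compressions}
Let $M$ be a symmetric $n\times n$ matrix. Let $V=(v_1,\dots,v_r)$ have independent columns, with Gram--Schmidt basis $\hat v_1,\dots,\hat v_r$. Write $M^{(j)}$ for the compression of $M$ to $\{v_1,\dots,v_j\}^\perp$. We call $(M,V)$ \emph{$\alpha$-good} if, for each $0\le j<r$, all but at most $\kappa n$ eigenvalues of $M^{(j)}$ have the following two properties:
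\begin{itemize}
\item the eigenvalue is at distance at least $\alpha e^{-C_2L}$ from all the others;
\item its unit eigenvector $\varphi$ satisfies $|\langle\varphi,\hat v_{j+1}\rangle|\ge\alpha\omega$.
\end{itemize}
This notion is invariant under orthogonal changes of basis and under rescaling of $V$.

\begin{lemma}\label{lem:good}
Given $C_1$, one can choose $C_2$ and $C_3$ so that the following hold.
\begin{enumerate}[(i)]
\item If all gaps of $M$ are at least $e^{-C_1L}/2$ and $V$ is standard gaussian, then $(M,V)$ is $2$-good with probability $1-\exp(-\Omega(\kappa^2nL))$.
\item Suppose $\|M\|=n^{O(1)}$ and the singular values of $V$ lie in $[1,n]$. If $(M,V)$ is $\alpha$-good with $\alpha\in\{1,2\}$, then every pair within distance $e^{-C_3L}$ of it is $\alpha/2$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $v_1,\dots,v_j$, the vector $\hat v_{j+1}$ is uniform on a sphere. Let $q=\lfloor\kappa n/4^r\rfloor$. The probability that $q$ of its coordinates in an eigenbasis of $M^{(j)}$ are below $2\omega$ is at most $2^nO(\omega\sqrt n)^q=\exp(-\Omega(\kappa^2nL))$. Suppose this happens for no $j$.

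Let $\lambda_a$ be an eigenvalue of $M^{(j)}$ at distance at least $d$ from the others, whose coordinate is at least $2\omega$. In the sum $\sum_b\langle\varphi_b,\hat v_{j+1}\rangle^2/(\lambda_b-z)$, the term $b=a$ dominates when $|z-\lambda_a|<\omega^2d$. Hence $M^{(j+1)}$ has no eigenvalue in this range. By interlacing, an eigenvalue of $M^{(j+1)}$ lying between two such $\lambda_a$ is at distance at least $\omega^2d$ from its neighbours. So at each step the number of exceptions at most doubles and then grows by $q$. This proves (i).

For (ii), the two Gram--Schmidt frames are related by an orthogonal matrix within $n^{O(1)}e^{-C_3L}$ of the identity. The claim follows from the inequalities of Weyl and Davis--Kahan.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $B$ be a symmetric $d\times d$ matrix, $e$ a unit vector, and $I_1,\dots,I_d$ intervals. Consider the set of $z\in\R^d$, $|z|\le R$, such that for at least $d-q$ indices $a$, the $a$-th eigenvalue of $B+ze^T+ez^T$ is simple, lies in $I_a$, and has $|\langle\varphi_a,e\rangle|\ge\omega/2$. This set has volume at most
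$$12^d(2R)^q\,\omega^{-(d-q)}\max_{|G|=d-q}\prod_{a\in G}|I_a|.$$
\end{lemma}

\begin{proof}
Use a basis consisting of $e$ and eigenvectors of the compression of $B$ to $e^\perp$. The characteristic polynomial is then an affine function of the corner entry and of the squares of the border entries.

Fix a set $G$ of $d-q$ indices with the stated properties, in at most $2^d$ ways. The gradients $\nabla_z\lambda_a=2\langle\varphi_a,e\rangle\varphi_a$ are orthogonal. By the Cauchy--Binet formula, there are $d-q$ coordinates of $z$ with respect to which $(\lambda_a)_{a\in G}$ has Jacobian at least $2^{-d/2}\omega^{d-q}$ in absolute value. Choose them, in at most $2^d$ ways, and fix the values of the other $q$.

Prescribing $(\lambda_a)_{a\in G}$ gives a square system of affine equations in the remaining squares and the corner entry (if it is free). If there is a preimage with nonzero Jacobian, then this system is nonsingular by the chain rule. So there are at most $2^d$ preimages, and the area formula finishes the proof.
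\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

{\it Step 1: conditioning.} Add independent variables, uniform on $[0,\delta/\sqrt n]$, to the diagonal of $X_n$. The result is still a Wigner matrix with bounded sub-gaussian moments, and the eigenvalues move by at most $\delta/\sqrt n$. We recall Minami's estimate \cite{CGK}: if a fixed symmetric matrix is perturbed by independent diagonal entries with densities at most $A$, then an interval $J$ contains two eigenvalues with probability $O(An|J|)^2$. So for suitable $C_1$, conditionally on any original matrix of norm $n^{O(1)}$, all new gaps exceed $e^{-C_1L}$ with probability at least $1/2$.

Let $\CE$ be the event, for the modified matrix, that
$$\max_i|\lambda_i-x_i|\le2\delta/\sqrt n,\qquad\min_i\delta_i\ge e^{-C_1L},\qquad\|X_n\|\le Q\sqrt n.$$
The probability in the theorem is at most $2\P(\CE)+e^{-\Omega(Q^2n)}$. Write $\P(\CE)=e^{-\Delta}$. We may assume $\P(\CE)\ge\delta^{rn}$, so that $\Delta\le nQ$. Our goal is
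\begin{equation}\label{goal}
e^{-\Delta}\le e^{O(\kappa)nL}\,\Pi,\qquad\Pi:=\prod_{j=0}^{r-1}\prod_{a=1}^{n-j}\big(6\delta+\sqrt n(x_{a+j}-x_a)\big).
\end{equation}
This suffices. Indeed, $6\delta+y\le6(1+y)\min\{1,\delta+y\}$ for $y\ge0$. Since $\CE$ is nonempty, all $x_a$ are $n^{O(1)}$ and all but $\sqrt n$ of them are $O(Q\sqrt n)$. By the AM--GM inequality, the product of the factors $6(1+y)$ is at most $O(Q)^{rn}n^{O(\sqrt n)}$.

Condition on $\CE$, and apply a uniformly random permutation $\pi$ to the rows and columns of both $F_n$ and $X_n$. Call the results $F$ and $X$, and put $M=F+X$. Then $X=U\Lambda U^T$ is admissible, and given $\pi$ its law has relative entropy $\Delta$.

Fix a spectral decomposition of $F_n$, and let $w_i$ be the permuted eigenvectors with nonzero eigenvalue. Let $\CD_0$ consist of $[\Lambda]_\rho$ and the vectors $[U^Tw_i]_\rho$. It has entropy $O(n^{3/2}s)=o(kn)$, it determines $U^TMU$ up to an error $\rho n^{O(1)}$, and the vectors $U_l$ remain exchangeable given $\CD_0$. We choose $\beta\ge1$ so large that all the errors $\rho n^{O(1)}$ below are smaller than $e^{-C_3L}$, $e^{-C_1L}/4$ and $\delta/\sqrt n$.

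{\it Step 2: resampling.} Take disjoint sets $T,T'$ of $k$ indices, and $J\subset T'$ with $|J|=r$. Form $X^*$ and $E$ as in Lemma \ref{lem:resample}, with $t=k$ and conditioning also on $\pi$. The spectrum of $M^*=F+X^*$ satisfies the conditions of $\CE$. Let $V_0\in\R^{n\times r}$ consist of the columns of $X^*-X$ indexed by $J$; they are supported on $T$. Let $\CG$ be the event that the singular values of $V_0$ lie in $[\sqrt k,2\sqrt k]$ and $(M^*,V_0)$ is $1$-good. We claim that
\begin{equation}\label{goodlikely}
\P(\CG^c)\ll\theta/\kappa^2.
\end{equation}

Split $T'$ into groups of $r$ indices, discarding fewer than $r$. The groups are exchangeable. The comparison with $E^\circ$ therefore shows that $V_0^TV_0/k\to2I$ in probability, so the condition on singular values fails with probability $o(1)$.

Define $U^*$ and $\CD_0^*$ from $X^*$, and put $\Xi=\sqrt{n/k}\,U^{*T}V_0$. Apply Theorem \ref{thm:entropy} to the vectors $U^*_l$, $l\in T$, then Lemma \ref{lem:resample}, and then subadditivity over the groups. This gives
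$$H_\rho(\Xi|\CD_0^*)\ge(1-O(\theta))rns.$$
On the other hand, $\Xi$ is always of size $n^{O(1)}$. When the condition on singular values holds, it lies in a ball of radius $O(\sqrt n)$, which meets $\rho^{-rn}e^{O(n)}$ cells of side $\rho$. Suppose that in addition $(M^*,V_0)$ is not $1$-good, and let $\tilde M$ be the approximation to $U^{*T}M^*U^*$ determined by $\CD_0^*$. By Lemma \ref{lem:good}(ii), no point $\Xi'$ in the cell of $\Xi$ makes $(\tilde M,\Xi')$ $2$-good. The gaussian density is at least $e^{-O(n)}$ on the ball, so by Lemma \ref{lem:good}(i) there are only $\rho^{-rn}\exp(-\Omega(\kappa^2nL))$ such cells. Hence
$$H_\rho(\Xi|\CD_0^*)\le rns-\Omega(\kappa^2nL)\,\P(\CG^c)+o(nL),$$
and \eqref{goodlikely} follows.

{\it Step 3: a lower bound for entropy.} Let $u=(U_l)_{l\in J}\in\R^{n\times r}$. The conditional entropy of $[\sqrt nU_{i+1}]_\rho$, given $\CD_0$ and the preceding $i$ rounded vectors, is nonincreasing in $i$ and at most $ns+O(n)$. By Theorem \ref{thm:entropy} with $K=4k$, it is at least $(1-O(\theta))ns$ for $i\le2k$.

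Let $\CD$ consist of the following:
\begin{itemize}
\item $\CD_0$, and the vectors $[\sqrt nU_l]_\rho$ for $l\in(T\cup T')\setminus J$;
\item the entries of $X$ in $T\times J$, rounded at scale $\rho$;
\item the entries of $X^*$ in $T\times T'$, exactly.
\end{itemize}
The second item has entropy $O(ks)=o(n)$. The third depends on $(\pi,X,U)$ only through $\pi$ and the entries that were not redrawn. By the chain rule for relative entropy, its mutual information with $(\pi,X,U)$ is at most $\Delta$. Therefore
\begin{equation}\label{lower}
H_\rho(\sqrt n\,u|\CD)\ge(1-O(\theta))rns-\Delta.
\end{equation}

{\it Step 4: an upper bound.} Since $X_{ab}=U_a^T\Lambda U_b$, the data $\CD$ determine $X^*-X$ up to an error $\rho n^{O(1)}$. With $V=U^TV_0$ we have
$$U^TM^*U=B+uV^T+Vu^T,$$
where $B-U^TMU$ involves only the vectors $U_l$ with $l\in(T\cup T')\setminus J$. So $\CD$ determines approximations $\tilde B,\tilde V$ to $B,V$ with errors $\rho n^{O(1)}$. Put $M(u')=\tilde B+u'\tilde V^T+\tilde Vu'^T$.

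On $\CG$, the singular values of $\tilde V$ lie in $[\sqrt k/2,3\sqrt k]$. Moreover, the whole cell of side $\rho/\sqrt n$ containing $u$ lies in the set $\Omega$ of those $u'$, $|u'|\le2r$, for which $(M(u'),\tilde V)$ is $\frac12$-good and $|\lambda_a(M(u'))-x_a|\le3\delta/\sqrt n$ for all $a$.

We bound the volume of $\Omega$. Write $\tilde V=\hat VR$ by Gram--Schmidt, and substitute $z=u'R^T$. Then $u'\tilde V^T=\sum_iz_i\hat v_i^T$, and the substitution multiplies volumes by at least $(\sqrt k/2)^{rn}$. Fix the $O(1)$ coordinates $\langle z_i,\hat v_l\rangle$ with $l<i$. The compression $M(u')^{(j)}$ does not depend on $z_1,\dots,z_j$. As a function of the remaining coordinates of $z_{j+1}$, it has the form in Lemma \ref{lem:volume} with $e=\hat v_{j+1}$. By interlacing, its $a$-th eigenvalue lies in
$$[x_a-3\delta/\sqrt n,\ x_{a+j}+3\delta/\sqrt n].$$
These intervals have lengths between $e^{-O(L)}$ and $e^{O(L)}$. Integrating over $z_1,\dots,z_r$ in turn, with $q=\lfloor\kappa n\rfloor$, gives $\operatorname{vol}\Omega\le k^{-rn/2}e^{O(\kappa)nL}\Pi$.

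Since $n/k\ll Q^4$, on $\CG$ there are at most $\rho^{-rn}e^{O(\kappa+\theta)nL}\Pi$ possible cells for $u$; this bound is at least $1$ because $\rho\le\delta$. Off $\CG$ there are $e^{O(ns)}$. By \eqref{goodlikely},
$$H_\rho(\sqrt n\,u|\CD)\le rns+\log\Pi+O(\kappa+\theta/\kappa^2)nL.$$
Comparing with \eqref{lower} and taking $\theta\le\kappa^3$, we obtain \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{thm:gaps}}
We use Theorem \ref{thm:main} with $\eta/2$, and take $c\le\eta/4$. The event $\|X_n\|>n^{1/2+c}$ has probability $o(\delta^{rn})$ and can be discarded. Let $x_i=[\lambda_i]_{\delta/\sqrt n}$ and $y_i=\sqrt n(x_{i+1}-x_i)$, so that $y_i\le2t_i$ is a multiple of $\delta$.

All but $O(\sqrt n)$ of the $y_i$ have total $O(n^{1+c})$, so their integer parts can be chosen in $O(n^c)^n$ ways, the exceptional ones included. Given its integer part, $y_i$ has $O(\min\{1,t_i\}/\delta)$ possible values. There are $n^{O(1)}/\delta$ choices for $x_1$. Finally, $\delta+\sqrt n(x_j-x_i)\le3(t_i+\dots+t_{j-1})$. Summing the bound of Theorem \ref{thm:main} over these choices gives the claim. \qed

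\section{The leading digits}\label{sec:coarse}

In this section $X=U\Lambda U^T$ is admissible of size $m$, and $N:=mk$. A random variable is \emph{derived from $U$} if it is a function of $U$ and of independent randomness.

\begin{theorem}\label{thm:coarse}
Let $W$ be derived from $U$, with $I(U;W)=o(n^2)$. Let $Y$ be an $m\times k$ matrix of independent copies of $\xi$, independent of $(X,U,W)$. Then for $n^{-1/10}\le\sigma\le Q^{-3}$,
$$H_\sigma(U^TY|W)\ge N\log(1/\sigma)-O(N\log Q).$$
\end{theorem}

For a known $U$ and a sign matrix $Y$, the left side would be only $O(N)$. The rest of the entropy has to come from $U$, through the following fact.

\begin{lemma}\label{lem:unpred}
If $\CS$ is derived from $U$ and $I(U;\CS)=o(n^2)$, then $\E\big|\E(U|\CS)\big|^2=o(n)$.
\end{lemma}

\begin{proof}
Let $\varphi_a$ and $\hat\varphi_a$ be the columns of $U$ and of $\hat U=\E(U|\CS)$. As $\E|\hat U|^2=\E\sum_a\langle\varphi_a,\hat\varphi_a\rangle$, it suffices to show that $\E\sum_a\langle\varphi_a,\hat\varphi_a\rangle^2=o(n)$.

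Fix $h>0$ and partition $[-2,2]$ into $O(1/h)$ intervals $J$ of length at most $h$. Let $K_J=\sum_{\gamma_a\in J}\hat\varphi_a\hat\varphi_a^T$. Since $\|\hat U\|\le1$, we have $\|K_J\|\le1$ and $\sum_J\tr K_J\le m$. Let $0\le f_J\le1$ be $1/h$-Lipschitz, equal to $1$ within distance $h$ of $J$ and to $0$ beyond distance $2h$. By \eqref{rigid},
$$\E\sum_a\langle\varphi_a,\hat\varphi_a\rangle^2\le\sum_J\E\tr\big(K_Jf_J(X/\sqrt m)\big)+o(n).$$
Given $\CS$, the law of $X$ has average relative entropy $o(n^2)$. Lemma \ref{lem:transport} provides a Wigner matrix $X^\circ$, independent of $\CS$, with $\E|X-X^\circ|^2=o(n^2)$. Lipschitz functions act on symmetric matrices with the same Lipschitz constant in the Hilbert--Schmidt norm. So we may replace $X$ by $X^\circ$ at a cost $o(n)$.

The matrix $\E f_J(X^\circ/\sqrt m)$ lies between $0$ and $I$, is invariant under permutations, and has trace $O(hm)$ by \eqref{rigid}. It is therefore $O(h)$ times the identity on the orthogonal complement of $(1,\dots,1)$. Hence the sum is $O(hm)+o(n)$, and $h$ was arbitrary.
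\end{proof}

We also need a decomposition lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:decomp}
Let $x$ be a random vector in the unit ball of $\R^m$, and let $\alpha>0$. Then $x$ can be coupled with a random vector $\bar x$ in the unit ball so that $I(x;\bar x)\le1/\alpha$ and, for all $v\in\R^m$,
$$\E\big(e^{\langle v,x-\bar x\rangle}\,\big|\,\bar x\big)\le e^{\alpha|v|^2/4}.$$
In particular $\E(x|\bar x)=\bar x$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:coarse}]
By truncating and renormalizing $\xi$, and using Lemma \ref{lem:round}(ii), we may assume $|\xi|\le2\log n$. Put $Z=U^TY$. We will show that for each fixed $0<\eps<1$, and uniformly for $n^{-1/10}\le\tau\le Q^{-3}$,
\begin{equation}\label{onescale}
H_{\eps\tau}(Z|W)\ge H_\tau(Z|W)+N\log(1/\eps)-O(N).
\end{equation}
The theorem follows by iterating from $\tau=Q^{-3}$ down to $\sigma$, with $\log(1/\eps)=1/\theta$.

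{\it The chain.} Start from $Y_0=Y$. At each of $\ell=\lceil\tau^2N\rceil$ steps, choose a uniformly random position $(l,i)$ and replace the entry $y_{li}$ of $Y_b$ by a fresh copy $y'$ of $\xi$. Each $Y_b$ has the law of $Y$ and is independent of $(U,W)$. The matrix $U^TY_b$ changes by $(y'-y_{li})U_le_i^T$.

We split this increment in two. Put $S_0=Z$. Having defined $S_b$, let
$$\CS_b=(W,\ Y_b,\ [S_b]_{n^{-10}}).$$
For every $l$, apply Lemma \ref{lem:decomp} to the conditional law of $U_l$ given $\CS_b$, with $\alpha=(\log n)/n$. This gives $U_l=\bar U_l+R_l$, where the $\bar U_l$ are generated independently given $\CS_b$ and $U$. Then draw $(l,i)$ and $y'$, and set
$$\zeta_b=(y'-y_{li})R_le_i^T,\qquad S_{b+1}=S_b+\zeta_b.$$
All these vectors have size $n^{O(1)}$, so
$$I\big(U;\CS_b,(\bar U_l)_l\big)\le I(U;W)+O(N\log n)+m/\alpha=o(n^2).$$
Since $\bar U_l=\E(U_l|\CS_b,\bar U_l)$, Lemma \ref{lem:unpred} gives, uniformly in $b$,
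\begin{equation}\label{means}
\E\sum_l|\bar U_l|^2=o(n).
\end{equation}

{\it The remainder is small.} The difference $U^TY_\ell-S_\ell$ is the sum of the increments $(y'-y_{li})\bar U_le_i^T$. With probability $1-n^{-10}$, every row of $Y_b$ has squared length at most $2k$. So by \eqref{means} each increment has second moment $o(1)$. Given everything before the choice of $(l,i,y')$, its mean is $-N^{-1}\sum_{l,i}y_{li}\bar U_le_i^T$, which has norm at most $\|Y_b\|\sqrt m/N$. Separating the martingale part from the drift and using $\tau\le Q^{-3}$, we get
\begin{equation}\label{remainder}
\big(\E|U^TY_\ell-S_\ell|^2\big)^{1/2}\le o(\sqrt\ell)+\tau^2n^{1+o(1)}=o(\tau\sqrt N).
\end{equation}

{\it The covariance of $\zeta_b$.} Let $\Gamma_l=\E(R_lR_l^T|\CS_b)$. Then $\|\Gamma_l\|\le\alpha$ and $\tr\Gamma_l\le1$. Because $\sum_lU_lU_l^T=I$, we have
$$0\le I-\sum_l\Gamma_l=\sum_l\E(\bar U_l\bar U_l^T|\CS_b)\le I,$$
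and so $\E|I-\sum_l\Gamma_l|^2=o(n)$. Given $\CS_b$, the vector $\zeta_b\in\R^N$ has mean zero. Its covariance $\Sigma$ is block diagonal, with $i$-th block $N^{-1}\sum_l(1+y_{li}^2)\Gamma_l$. Put $a=2/N$, and let $A$ be the matrix with entries $y_{li}^2-1$. Then
$$N^2|\Sigma-aI|^2\le2\|A\|^2\sum_l|\Gamma_l|^2+8k\Big|I-\sum_l\Gamma_l\Big|^2.$$
Here $\E\|A\|^2\le n^{1+o(1)}$ and $\sum_l|\Gamma_l|^2\le m\alpha$. Thus
\begin{equation}\label{cov}
\E|\Sigma-aI|^2=o(1/N).
\end{equation}

{\it Gaussian replacement.} Let $v_b=\eps^2\tau^2+a(\ell-b)$, and abbreviate $v=v_b$. Given $\CS_b$, let $\chi^2$ be the chi-square divergence of the law of $\zeta_b+\sqrt{v-a}\,g$ from that of $\sqrt v\,g$. Let $\zeta,\zeta'$ be conditionally independent copies of $\zeta_b$, and put
$$P_1=\frac{\langle\zeta,\zeta'\rangle}v,\qquad P_2=\frac{a(|\zeta|^2+|\zeta'|^2)}{2v^2},\qquad w=\frac1{Nv^2}\le n^{-3/2}.$$
A gaussian integral gives, with expectations conditional on $\CS_b$,
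$$1+\chi^2=(1-a^2/v^2)^{-N/2}\ \E\exp\Big(\frac{P_1-P_2}{1-a^2/v^2}\Big).$$
We have $0\le P_2\le n^{o(1)}w$ and $\E P_1=0$. The variable $P_1$ vanishes unless $\zeta$ and $\zeta'$ use the same column $i$, which has probability $1/k$. In that case it is sub-gaussian at scale $n^{-1/2+o(1)}/v\le n^{-0.3+o(1)}$. In particular
$$\E|P_1|^3e^{2|P_1|}\le k^{-1}n^{-3/2+o(1)}v^{-3}=o(w).$$
The terms involving $P_1P_2$ and $P_2^2$ are also $o(w)$. Taylor expansion therefore yields
$$\chi^2=\frac{Na^2}{2v^2}+\frac{|\Sigma|^2}{2v^2}-\frac{a\tr\Sigma}{v^2}+o(w)=\frac{|\Sigma-aI|^2}{2v^2}+o(w).$$
By \eqref{cov}, $\chi^2$ is $o(w)$ on average. Talagrand's inequality \cite{Ta} bounds the squared $W_2$ distance to $\sqrt v\,g$ by $2v$ times the relative entropy, and hence by $2v\chi^2$.

Measure distances by the root mean square, over $W$, of the $W_2$ distance between conditional laws given $W$. Since $\CS_b$ determines $S_b$ up to an error $n^{-9}$, the distance between $S_{b+1}+\sqrt{v_{b+1}}\,g$ and $S_b+\sqrt{v_b}\,g$ is $o(1/(\tau\sqrt N))$. Summing over $b<\ell$, the distance between $S_\ell+\eps\tau g$ and $Z+\sqrt{v_0}\,g$ is $o(\tau\sqrt N)$.

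Now use \eqref{remainder}, and recall that $U^TY_\ell$ has the same conditional law as $Z$. It follows that $Z$ and $Z+\sqrt{v_0}\,g$ are at distance at most $2\eps\tau\sqrt N$. As $\tau^2\le v_0\le4\tau^2$, parts (ii) and (iii) of Lemma \ref{lem:round} give
$$H_{\eps\tau}(Z|W)\ge H_\tau(Z|W)+H_{\eps\tau}(Z+\sqrt{v_0}\,g\,|Z,W)-O(N).$$
The middle term on the right is at least $N\log(1/\eps)-O(N)$. This proves \eqref{onescale}.
\end{proof}

\section{The remaining digits: proof of Theorem \ref{thm:entropy}}\label{sec:fine}

Choose $n^{-1/10}\le\sigma\le n^{-1/20}$ so that $e^{-s}=\sigma^{b_0}$ for an integer $b_0$. Let $j_0=\lceil Q^2\rceil$, and let $j$ range over $j_0<j\le j_0+\lceil Q\rceil$.

For the leading $m\times m$ minor of the given matrix, let $B_i\in\R^{m\times k}$ have columns $\sqrt nU_l$, $(i-1)k<l\le ik$. Define
$$\Phi_j(m,\rho):=I\big(B_1,\dots,B_j;\ (B_1,\dots,B_j)+\rho g\big),$$
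and let $\Phi(m,\rho)$ be the average of $\Phi_j(m,\rho)$ over $j$. We use gaussian noise here because it is invariant under rotations. Rounding all $j$ blocks would create errors larger than the gain from one step.

\begin{theorem}[One step]\label{thm:step}
Let $n/2\le m\le n-k$, $N=mk$, $p=1/j_0$ and $e^{-s}\le\rho\le\sigma$. Then
$$\Phi(m+k,\rho)\ge(1-p)\Phi(m,\rho)+p\,\Phi(m,\rho/\sigma)+N\log(1/\sigma)-O(N\log Q).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:entropy}, assuming Theorem \ref{thm:step}]
Let $t_0=\lceil b_0/(\theta p)\rceil$, so that $t_0k=o(n)$. For $0\le t\le t_0$ and $0\le b\le b_0$, put $f(t,b)=\Phi(n-(t_0-t)k,\sigma^b)\ge0$. For $b\ge1$,
$$f(t+1,b)\ge(1-p)f(t,b)+pf(t,b-1)+G,\qquad G=(1-O(\theta))kn\log(1/\sigma).$$
By induction, $f(t,b)\ge G\,\E\min\{t,\nu_b\}$, where $\nu_b$ is the time of the $b$-th success in independent trials with success probability $p$. We have $\E\nu_b=b/p$ and $\E(\nu_b-t)_+\le\E\nu_b^2/4t\le(b/p)^2/2t$. Therefore
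$$\Phi(n,e^{-s})\ge(1-\theta)Gb_0/p=(1-O(\theta))j_0kns.$$
By Lemma \ref{lem:round}(iv) and monotonicity in $j$, the theorem holds for $K=(j_0+\lceil Q\rceil)k\ge n/Q^2$. For exchangeable variables the entropy per variable is nonincreasing in their number, so it holds for all smaller $K$.
\end{proof}

It remains to prove Theorem \ref{thm:step}. Let $X=U\Lambda U^T$ and $X^+=U^+\Lambda^+U^{+T}$ be the minors of sizes $m$ and $m+k$. Let $Y$ be the upper right $m\times k$ block of $X^+$, and put
$$Z:=U^TY,\qquad W_j:=(B_1,\dots,B_{j-1})+\rho g.$$
We use the same noise for all $j$, so that $W_{j+1}=(W_j,\tilde B_j)$, where $\tilde B_j$ is the noisy version of $B_j$.

\subsection{Passing to the larger matrix}

\begin{lemma}\label{lem:level}
$\Phi_j(m+k,\rho)\ge\Phi_{j-1}(m,\rho)+H_\rho(Z|W_j)-O(N\log Q)$.
\end{lemma}

\begin{proof}
Let $V$ have columns $U^+_l$, $m<l\le m+k$, and let $\Psi=U^{+T}\binom U0$. Then $(\Psi,V)$ is an orthogonal matrix, and
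\begin{equation}\label{intertwine}
\Lambda^+\Psi=\Psi\Lambda+VZ^T,\qquad Z=\Psi^T\Lambda^+V,\qquad B_i^+=\Psi B_i,
\end{equation}
where $B_i^+$ are the blocks formed from $U^+$. We first show that $V$ nearly determines $\Psi$.

Reveal $\sqrt nV$ at scale $\rho Q^{-8}$, and $\Lambda,\Lambda^+$ at scale $\rho n^{-10}$. For each outcome fix one configuration consistent with it, indicated by a subscript $0$. Then $|V-V_0|\le\eps_1:=\rho Q^{-8}\sqrt k$. Both $\Psi_0^TV$ and $V_0^T\Psi$ have Hilbert--Schmidt norm at most $\eps_1$. So $P:=\Psi_0^T\Psi$ satisfies $|\Psi-\Psi_0P|\le\eps_1$. Computing $\Psi_0^T\Lambda^+\Psi$ from the first identity in \eqref{intertwine} for each of the two configurations, we also get
$$|\Lambda_0P-P\Lambda_0|\ll Q\sqrt n\,\eps_1.$$
Hence the entries $P_{ab}$ for which the $a$-th and $b$-th eigenvalues in $\Lambda_0$ differ by more than $Q^{-5}\sqrt n$ have total norm $O(Q^6\eps_1)$. By \eqref{rigid}, the expected number of other pairs $(a,b)$ is $O(Q^{-5}n^2)=O(N/Q)$. Reveal those entries at scale $\rho n^{-10}$, at an entropy cost $O(Ns/Q)=o(N)$.

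Let $\CD$ be all the revealed data. It determines an isometry $\tilde\Psi$ with $|\Psi-\tilde\Psi|\ll\rho Q^{-2}\sqrt k$, and hence determines $Z$ up to an error $O(\rho\sqrt N)$. By Lemma \ref{lem:round}(i),
\begin{equation}\label{cheap}
H(\CD\,|\sqrt nV+\rho g)=O(N\log Q).
\end{equation}

Let $\mathcal X=(X^+,U,U^+)$ and $W^+=(B_1^+,\dots,B^+_{j-1})+\rho g$, with fresh noise. By exchangeability and \eqref{cheap},
\begin{align*}
\Phi_j(m+k,\rho)&=I(\mathcal X;\sqrt nV+\rho g,W^+)\\
&\ge H(\CD)+I(\mathcal X;\tilde\Psi^TW^+|\CD)-O(N\log Q).
\end{align*}
Now $\tilde\Psi^TW^+$ is $\tilde\Psi^T\Psi(B_1,\dots,B_{j-1})$ plus gaussian noise of variance $\rho^2$. The matrix $(B_1,\dots,B_{j-1})$ has norm $\sqrt n$, so replacing $\tilde\Psi^T\Psi$ by the identity changes it by $O(\rho Q^{-2}\sqrt N)$. By Lemma \ref{lem:round}(v), in dimension $O(Q^2N)$, the mutual information changes by $o(N)$. Finally,
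$$H(\CD)+I(\mathcal X;W_j|\CD)=\Phi_{j-1}(m,\rho)+H(\CD|W_j),$$
and $H(\CD|W_j)\ge H_\rho(Z|W_j)-O(N)$.
\end{proof}

\subsection{Shifting the digits}

\begin{lemma}\label{lem:shift}
There are numbers $d_j\ge0$ with $\sum_jd_j=O(Ns)$ such that
$$H_\rho(Z|W_j)\ge N\log(1/\sigma)+H_{\rho/\sigma}(B_j|W_j)-d_j-O(N\log Q).$$
\end{lemma}

\begin{proof}
Resample $X^+$ as in Lemma \ref{lem:resample}, with $t=\lfloor\sigma^2n\rfloor$, with $T$ the index set of $B_j$, and with $T'$ the last $k$ indices. This leaves $X$, $U$ and $W_j$ unchanged, and replaces $Z$ by
$$Z^*=Z+B_jE/\sqrt n.$$
The pairs $(Z^*,W_j)$ and $(Z,W_j)$ have the same law, and $\E|Z^*-Z|^2=\E|E|^2\ll\sigma^2N$. Put $\CZ=([Z]_\rho,[Z]_\sigma)$. By Lemma \ref{lem:round}(ii) and (iii), and then Lemma \ref{lem:resample},
\begin{align*}
H_\rho(Z|W_j)&\ge H_\sigma(Z|W_j)+H_\rho(B_jE/\sqrt n\,|W_j,\CZ)-O(N)\\
&\ge H_\sigma(Z|W_j)+H_{\rho/\sigma}(B_j|W_j,\CZ)-O(N\log Q).
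\end{align*}

Since $H_{\rho/\sigma}(B_j|\tilde B_j)=O(N)$, removing $\CZ$ from the last conditioning increases the entropy by at most $d_j+O(N)$, where $d_j:=I(\tilde B_j;\CZ|W_j)$. The chain rule gives $\sum_jd_j\le H(\CZ)=O(Ns)$.

It remains to bound $H_\sigma(Z|W_j)$. Given $(X,U,W_j)$, the law of $Y$ has average relative entropy at most $nQ$. By Lemma \ref{lem:transport}, we can replace $Y$ by an independent matrix of independent copies of $\xi$, with mean square error at most $n^{1.6}\le\sigma^2N$. Also $I(U;W_j)=O(jNs)=o(n^2)$. Theorem \ref{thm:coarse} now gives $H_\sigma(Z|W_j)\ge N\log(1/\sigma)-O(N\log Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
For $0\le i\le j$, let $\psi(i)$ be the information about $(B_1,\dots,B_j)$ obtained by observing $i$ of the blocks with noise $\rho$ and the others with noise $\rho/\sigma$. Realize the coarse observations by adding further noise to the fine ones. Then $\psi(i)-\psi(i-1)$ is, up to a constant, the differential entropy of the $i$-th fine observation given all the coarse ones and the previous fine ones. By exchangeability this is nonincreasing in $i$. So $\psi$ is concave and nondecreasing. As $1/j\le p$,
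$$\psi(j-1)\ge(1-p)\Phi_j(m,\rho)+p\,\Phi_j(m,\rho/\sigma).$$
By Lemma \ref{lem:round}(iv), $\Phi_{j-1}(m,\rho)+H_{\rho/\sigma}(B_j|W_j)=\psi(j-1)+O(N)$. Combine this with Lemmas \ref{lem:level} and \ref{lem:shift}, and average over $j$. The average of $d_j$ is $O(Ns/Q)=o(N)$, and the theorem follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:decomp}}\label{app}

For a probability measure $q$ on the closed unit ball, put
$$z_q(x)=\int e^{-|x-y|^2/\alpha}\,dq(y).$$
By compactness, some $q$ minimizes the weakly continuous functional $-\E\log z_q(x)$. By the measurable maximum theorem it can be chosen to depend measurably on the law of $x$, so the lemma may be applied to conditional laws. Moving $q$ towards a point mass at $y$ shows that
$$\phi(y):=\E\,\frac{e^{-|x-y|^2/\alpha}}{z_q(x)}\le1$$
for all $y$ in the ball. Projecting $y$ onto the ball can only increase $\phi$, so the inequality holds on all of $\R^m$. As $\int\phi\,dq=1$, equality holds $q$-almost everywhere.

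Give $(x,\bar x)$ the density $e^{-|x-y|^2/\alpha}/z_q(x)$ with respect to the product of the law of $x$ and $q$. The marginals are then the law of $x$ and $q$. Comparing $q$ with the point mass at $0$,
$$I(x;\bar x)\le-\E\log z_q(x)\le\E|x|^2/\alpha\le1/\alpha.$$
Finally, for every $h\in\R^m$,
$$\E\Big(\exp\frac{2\langle h,x-\bar x\rangle-|h|^2}{\alpha}\ \Big|\ \bar x\Big)=\phi(\bar x+h)\le1.$$
Take $h=\alpha v/2$. \qed

\end{document}
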